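\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,tikz}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\APX}{\mathsf{APX}}
\newcommand{\gap}{\operatorname{gap}}

\title{An $(11/10+\eps)$-Approximation for $(1,2)$-TSP\\ via Cycle-Restricted 2-Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In the $(1,2)$-Traveling Salesman problem every distance is $1$ or $2$, and we look for a shortest tour. This is a classical application of triangle-free 2-matchings, which Papadimitriou and Yannakakis used to obtain a $7/6$-approximation. The best known ratio is $8/7$, proved by Berman and Karpinski in 2006.

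We give a polynomial-time $(11/10+\eps)$-approximation. It comes from a tight analysis of local search for 2-matchings that avoid an arbitrary family of cycles. If $g$ is the smallest forbidden length larger than $4$, then local search achieves the ratio $1-\frac{1}{2g}-\eps$, and in general it cannot exceed $1-\frac1{2g}$. The known PTASs for triangle-free and square-free 2-matching are the limit case $g=\infty$.
\end{abstract}

\section{Introduction}

An instance of $(1,2)$-TSP consists of $n\geq 3$ points with symmetric distances in $\{1,2\}$, and the task is to find a shortest tour. Let $G=(V,E)$ be the graph formed by the pairs at distance $1$. A tour with $t$ edges in $G$ has length $2n-t$, so the problem asks how close $G$ is to being Hamiltonian.

The natural relaxation is a (simple) \emph{2-matching}, that is, a set of edges in which every node has degree at most $2$. The cycles of a 2-matching must be broken to get a tour, so one would like to exclude the short ones. Using Hartvigsen's algorithm for triangle-free 2-matching \cite{H84,H24}, Papadimitriou and Yannakakis \cite{PY93} obtained a $7/6$-approximation. This was lowered to $65/56$ by Bl\"aser and Ram \cite{BR05}, and to $8/7$ by Berman and Karpinski \cite{BK06}. We are not aware of any improvement in the twenty years since.

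Bosch-Calvo, Grandoni and Jabal Ameli \cite{BGJ23} showed that local search is a PTAS for triangle-free 2-matching, and Noguchi and Terao \cite{NT26} recently extended this to cycles of length at most $4$. Here we apply local search far outside the range where it is a PTAS: we forbid all cycles of length up to $1/\eps$, and we determine exactly how much is lost.

\begin{theorem}\label{thr:tsp}
For every constant $\eps>0$, there is a deterministic polynomial-time $(11/10+\eps)$-approximation algorithm for $(1,2)$-TSP.
\end{theorem}

Theorem \ref{thr:tsp} follows from a result that covers all cycle-restricted 2-matching problems at once. Let $\calC$ be any family of cycles of $G$, given by a polynomial-time membership test. A 2-matching is \emph{$\calC$-free} if it contains no member of $\calC$.

\begin{theorem}\label{thr:general}
Fix an integer $g\geq 5$ and $\eps>0$. If no member of $\calC$ has length in $\{5,\ldots,g-1\}$, then local search gives a polynomial-time $(1-\frac{1}{2g}-\eps)$-approximation for the maximum-cardinality $\calC$-free 2-matching.
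\end{theorem}

For $g=5$ the hypothesis is empty, so the ratio $9/10-\eps$ holds for \emph{every} family $\calC$. Forbidding all cycles gives the Maximum Path Cover problem, for which the best previous ratio was $6/7$ \cite{BK06}. If $\calC$ contains only triangles and squares, then $g$ can be taken arbitrarily large and we get a PTAS, as in \cite{BGJ23,NT26}. The bound is tight for each $g$.

\begin{theorem}\label{thr:tight}
For all integers $g\geq 5$ and $K\geq 1$, there is a graph $G$, say with $n$ nodes, that contains:
\begin{enumerate}\itemsep0pt
\item a 2-matching with $n$ edges and no cycle of length at most $K$;
\item an acyclic 2-matching with $(1-\frac1{2g})n$ edges that cannot be turned into a larger 2-matching without cycles of length $g$ by adding and removing at most $K$ edges in total.
\end{enumerate}
\end{theorem}

The running time in Theorem \ref{thr:tsp} is $n^{2^{O(1/\eps^2)}}$, so its interest is theoretical. Section \ref{sec:overview} describes the algorithm and the plan of the analysis.

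\subsection{Related Work}

It is NP-hard to approximate $(1,2)$-TSP within a factor smaller than $535/534$ \cite{KS12}. Adamaszek, Mnich and Paluch \cite{AMP18} gave a faster $8/7$-approximation. Zhong \cite{Z25} proved that, for every fixed $k$, neither the $k$-Opt heuristic nor the local search of Berman and Karpinski with moves of size $k$ has a ratio below $11/10$. Theorem \ref{thr:tsp} shows that this value is attained, up to $\eps$, by a local search algorithm. The use of graphs of large girth in Theorem \ref{thr:tight} follows Zhong's lower bound.

Finding a 2-factor with no cycle of length at most $5$ is NP-hard, by an argument of Papadimitriou reported in \cite{CP80}. Hell, Kirkpatrick, Kratochv\'il and K\v{r}\'i\v{z} \cite{HKKK88} extended the hardness to every set of forbidden lengths not contained in $\{3,4\}$. For triangles, Paluch \cite{P23} gave another exact algorithm, and Kobayashi and Noguchi \cite{KN25} simplified the analysis of the PTAS of \cite{BGJ23}. A PTAS for the weighted case appears in \cite{BGKN26}.

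Restricted 2-matchings also serve as the starting point of approximation algorithms for 2-edge-connected and 2-vertex-connected spanning subgraphs (see \cite{BGJ23,NT26} and the references there). We do not improve the ratios for those problems.

\section{Preliminaries and Notation}

Graphs are simple and undirected. For $F\subseteq E$, we write $V(F)$ for the set of endpoints of the edges of $F$, and $d_F(v)$ for the number of edges of $F$ at node $v$. Paths and cycles are identified with their edge sets when convenient, and $\triangle$ denotes symmetric difference. The \emph{components} of a 2-matching $M$ are those of $(V,M)$. Each is a cycle or a path, where an isolated node counts as a path.

We fix $\calC$ and $g$ as in Theorem \ref{thr:general}, and a constant $\eps\in(0,1/2)$. We set
\[
\alpha:=1-\frac1{2g},\qquad L:=\lceil 1/\eps\rceil,\qquad \Delta:=7(2g+1)(2L+1),\qquad K:=(16g+1)^{\lceil\Delta/\eps\rceil+1}.
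\]
A cycle is \emph{forbidden} if it belongs to $\calC$ and has length at most $L$. A 2-matching is \emph{feasible} if it contains no forbidden cycle. A set $F\subseteq E$ is \emph{augmenting} for a feasible $M$ if $M\triangle F$ is feasible and $|M\triangle F|>|M|$. We let $\OPT$ be a feasible 2-matching of maximum cardinality.

\section{Overview of Our Approach}
\label{sec:overview}

\begin{figure}[t]
\caption{Local search for $\calC$-free 2-matching.}\label{alg:main}
\begin{algorithmic}[1]
\State $\APX\gets\emptyset$
\While{some set $F$ of at most $K$ edges is augmenting for $\APX$}
\State $\APX\gets\APX\triangle F$
\EndWhile
\State Delete one edge from each cycle of $\APX$ that belongs to $\calC$
\State \textbf{return} $\APX$
\end{algorithmic}
\end{figure}

The algorithm is shown in Figure \ref{alg:main}. During the search it tolerates members of $\calC$ longer than $L$, and it breaks them only at the end. Its guarantee rests on the next lemma.

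\begin{lemma}\label{lem:main}
Every feasible 2-matching $\APX$ with $|\APX|<(\alpha-\eps)|\OPT|$ has an augmenting set of at most $K$ edges.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thr:general}]
A 2-matching has at most $n$ edges, so the loop is executed at most $n$ times. Each search for $F$ takes time $n^{O(K)}$. When the loop ends, $|\APX|\geq(\alpha-\eps)|\OPT|$ by Lemma \ref{lem:main}. The members of $\calC$ contained in $\APX$ are disjoint and have more than $L$ edges each, so the last step deletes at most $\eps|\APX|$ edges. The output is therefore $\calC$-free and has at least $(\alpha-2\eps)|\OPT|$ edges. Every $\calC$-free 2-matching is feasible, and hence has at most $|\OPT|$ edges. It remains to replace $\eps$ by $\eps/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thr:tsp}]
Let $G$ be the graph of the pairs at distance $1$, and let $\calC$ consist of its cycles with fewer than $n$ nodes. Suppose an optimal tour has $t$ edges in $G$. These edges form a $\calC$-free 2-matching, so Theorem \ref{thr:general} with $g=5$ returns a $\calC$-free 2-matching $M$ with $|M|\geq(9/10-\eps)t$. Now $M$ is either a Hamiltonian cycle or a collection of disjoint paths, and in both cases it is contained in a tour. Since $t\leq n\leq 2n-t$, the length of this tour is at most
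\[
2n-|M|\leq (2n-t)+\Big(\frac1{10}+\eps\Big)t\leq\Big(\frac{11}{10}+\eps\Big)(2n-t).\qedhere
\]
\end{proof}

The same proof gives the ratio $1+\frac1{2g}+\eps$ when $G$ has no cycle of length in $\{5,\ldots,g-1\}$. For instance, it gives $13/12+\eps$ when $G$ is bipartite.

We now outline the proof of Lemma \ref{lem:main}. For the analysis only, we move $\APX$ towards $\OPT$ by small changes that preserve its size. Such changes are not available everywhere, because they may close a forbidden cycle. The main point is that a path on which they are all blocked already has enough edges compared with $\OPT$. To make this precise, for a component $X$ of a feasible 2-matching $M$ we define
\[
\gap(X):=\sum_{v\in V(X)}\big(\alpha\, d_{\OPT}(v)-d_M(v)\big),
\]
and we call $X$ \emph{poor} if $\gap(X)>0$.

\begin{lemma}[Poor Paths]\label{lem:count}
Every poor component of $M$ is a path with fewer than $2g$ nodes. There are at least $\alpha|\OPT|-|M|$ poor components.
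\end{lemma}
\begin{proof}
A cycle has negative gap. A path with $k$ nodes has gap at most $2\alpha k-(2k-2)=2-k/g$. Thus a poor component is a path with $k<2g$, and its gap is below $2$. The gaps of all components add up to $2(\alpha|\OPT|-|M|)$.
\end{proof}

\begin{definition}\label{def:exchange}
Let $M$ be feasible. A set $D\subseteq E$ is \emph{neutral} for $M$ if $M\triangle D$ is feasible, has the same size as $M$, and shares more edges with $\OPT$ than $M$ does. An \emph{exchange at a poor path $P$} is an augmenting or neutral set $D$ with $|D|\leq 4g$ such that $V(D)$ has at most two nodes outside $P$: possibly a node $y$ joined to $P$ by an edge of $\OPT$, and possibly a neighbor of $y$ in $M$.
\end{definition}

The next lemma, proved in Section \ref{sec:exchange}, is where the ratio $\alpha$ comes from.

\begin{lemma}[Exchange]\label{lem:exchange}
For every feasible $M$ and every poor path $P$ of $M$, there is an exchange at $P$.
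\end{lemma}

We will perform many neutral exchanges in parallel, until an augmenting one appears. We then have to turn it into a small augmenting set for the solution we started from. Say that two edge sets $D$ and $D'$ are \emph{close in $M$} if $M$ contains a path with at most $L$ edges (possibly none) from $V(D)$ to $V(D')$. The following lemma is proved in Section \ref{sec:pullback}.

\begin{lemma}[Pull-Back]\label{lem:pullback}
Let $M$ be feasible. Let $D_1,\ldots,D_q$ be neutral sets for $M$ with at most $4g$ edges each, no two of which are close in $M$. Put $M':=M\triangle(D_1\cup\dots\cup D_q)$. Then:
\begin{enumerate}\itemsep0pt
\item $M'$ is feasible, $|M'|=|M|$, and $|M'\cap\OPT|\geq|M\cap\OPT|+q$.
\item If $F$ is augmenting for $M'$, then $M$ has an augmenting set of at most $(16g+1)|F|$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:main}]
We build feasible 2-matchings $M_0=\APX,M_1,M_2,\ldots$, all of size $|\APX|$. By Lemma \ref{lem:count}, $M_t$ has more than $\eps|\OPT|$ poor paths. Using Lemma \ref{lem:exchange}, choose an exchange at each of them. If one of the chosen exchanges is augmenting, we stop. Suppose that they are all neutral.

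A node $v$ is touched by at most $7$ chosen exchanges. One belongs to the path containing $v$, at most $2$ have $v$ in the role of $y$ in Definition \ref{def:exchange}, and at most $4$ have $v$ as a neighbor of $y$. Each exchange touches at most $2g+1$ nodes, and at most $2L+1$ nodes lie within distance $L$ of a given node in $M_t$. So each chosen exchange is close in $M_t$ to at most $\Delta$ chosen exchanges, itself included. Hence we can greedily select more than $\eps|\OPT|/\Delta$ of them, no two being close. Let $M_{t+1}$ be obtained by applying all the selected exchanges.

By Lemma \ref{lem:pullback}.1, $M_{t+1}$ is feasible, it has size $|\APX|$, and
\[
|M_{t+1}\cap\OPT|>|M_t\cap\OPT|+\eps|\OPT|/\Delta .
\]
The construction must therefore stop at some $M_T$ with $T\leq\Delta/\eps$, and $M_T$ has an augmenting set of at most $4g$ edges. After $T$ applications of Lemma \ref{lem:pullback}.2, we get an augmenting set for $M_0$ with at most $4g(16g+1)^T\leq K$ edges.
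\end{proof}

\paragraph{Comparison with \cite{BGJ23} and \cite{NT26}.}
The analysis in \cite{BGJ23} finds $|\OPT|-|\APX|$ edge-disjoint augmenting trails. By Theorem \ref{thr:tight}, no such statement can hold once cycles of length $5$ are forbidden. The idea of applying neutral exchanges in parallel rounds, and then tracing an augmentation back through the rounds, is due to Noguchi and Terao \cite{NT26}. Lemma \ref{lem:pullback} and the proof of Lemma \ref{lem:main} adapt their argument to longer cycles. In their setting an exchange exists at every node of deficient degree, which fails in ours. The new ingredient is Lemma \ref{lem:exchange}, which shows that the failures cost at most a fraction $\frac1{2g}$ of the optimum. Its proof uses the path rotations of P\'osa \cite{P76}.

\section{Proof of Lemma \ref{lem:exchange}}
\label{sec:exchange}

Let $P$ be a poor path of $M$, let $S$ be its node set, and let $k:=|S|<2g$. We suppose that there is no exchange at $P$, and we show that $\gap(P)\leq 0$, a contradiction. The plan is to find two disjoint sets of nodes, one at each end of the path, each of which pays for one endpoint (see Figure \ref{fig:blocked}). Every modification of $M$ considered below changes at most $2k\leq 4g$ edges and touches only nodes allowed by Definition \ref{def:exchange}.

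\begin{figure}[ht]
\centering
\begin{tikzpicture}[v/.style={circle,draw,inner sep=1pt,minimum size=7mm}]
\foreach \i in {1,...,10} \node[v] (x\i) at (1.3*\i,0) {$x_{\i}$};
\foreach \i/\j in {1/2,3/4,4/5,6/7,7/8,9/10} \draw[line width=2pt] (x\i)--(x\j);
\foreach \i/\j in {2/3,5/6,8/9} \draw[red] (x\i)--(x\j);
\draw[blue,thick,dashed] (x1) to[bend left=35] (x5);
\draw[blue,thick,dashed] (x6) to[bend left=35] (x10);
\foreach \i in {2,3,8,9} \draw[blue,thick,dashed] (x\i)--++(0,-1);
\end{tikzpicture}
\caption{The extremal case for $g=5$: a path of gap $0$ with both ends blocked. Thick edges are in $M\cap\OPT$, thin red edges in $M\setminus\OPT$, and dashed blue edges in $\OPT\setminus M$.}
\label{fig:blocked}
\end{figure}

A \emph{rerouting} is a path of $G$ with node set $S$ that contains at least as many edges of $\OPT$ as $P$. In particular, $P$ is a rerouting. Since $P$ is a component of $M$, replacing it by a rerouting preserves feasibility and size. As there is no exchange at $P$, it follows that
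\begin{equation}\label{eq:max}
\text{no path with node set $S$ contains more edges of $\OPT$ than $P$.}
\end{equation}

\begin{claim}\label{clm:leave}
No edge of $\OPT$ joins an endpoint of a rerouting to a node outside $S$.
\end{claim}
\begin{proof}
Let $z$ be an endpoint of a rerouting $R$, and suppose that $zy\in\OPT$ with $y\notin S$. Replace $P$ by $R$ and add $zy$. This creates no cycle, because $zy$ joins two different components. If $d_M(y)\leq 1$, we have an augmenting exchange. Otherwise, since $zy\in\OPT\setminus M$ and $d_{\OPT}(y)\leq 2$, some edge of $M$ at $y$ is not in $\OPT$. Removing it gives a neutral exchange.
\end{proof}

If $k=1$, Claim \ref{clm:leave} says that the only node of $P$ has no edge in $\OPT$, and so $\gap(P)=0$. From now on, $k\geq 2$.

For a rerouting $R=x_1x_2\ldots x_k$, a \emph{left chord} is an edge $x_1x_i\in\OPT$ with $i\geq 3$, and a \emph{right chord} is an edge $x_jx_k\in\OPT$ with $j\leq k-2$. By reversing $R$, any statement about left chords yields one about right chords.

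\begin{claim}[Rotation]\label{clm:rotate}
Let $x_1x_i$ be a left chord of a rerouting $R=x_1\ldots x_k$. Then:
\begin{enumerate}\itemsep0pt
\item $x_{i-1}x_i\in\OPT$, and $x_{i-1}x_{i-2}\ldots x_1x_ix_{i+1}\ldots x_k$ is a rerouting.
\item $i<k$ and $x_ix_{i+1}\notin\OPT$.
\item The cycle $x_1x_2\ldots x_ix_1$ is forbidden.
\end{enumerate}
\end{claim}
\begin{proof}
(1) The stated path is obtained from $R$ by adding $x_1x_i\in\OPT$ and removing $x_{i-1}x_i$. It is thus a rerouting, and by \eqref{eq:max} the removed edge is in $\OPT$.

(2) Suppose that $i=k$, and let $C$ be the cycle formed by $R$ and $x_1x_k$. If $C$ has an edge outside $\OPT$, deleting that edge gives a path that violates \eqref{eq:max}. Otherwise $C\subseteq\OPT$, so $C$ is not forbidden, and replacing $P$ by $C$ is an augmenting exchange. Hence $i<k$. The two edges of $\OPT$ at $x_i$ are $x_1x_i$ and $x_{i-1}x_i$, so $x_ix_{i+1}\notin\OPT$.

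(3) Replace $P$ by $R$, add $x_1x_i$, and remove $x_ix_{i+1}$. The result is a 2-matching of size $|M|$ with more edges of $\OPT$ than $M$, and its only new cycle is $x_1x_2\ldots x_ix_1$. If this cycle were not forbidden, we would have a neutral exchange.
\end{proof}

\begin{claim}[No Crossing]\label{clm:cross}
If a rerouting $R=x_1\ldots x_k$ has a left chord $x_1x_i$ and a right chord $x_jx_k$, then $i<j$.
\end{claim}
\begin{proof}
By Claim \ref{clm:rotate}.2 and its mirror image, we have $i<k$ and $j>1$, and neither $x_ix_{i+1}$ nor $x_{j-1}x_j$ is in $\OPT$. If $i=j$, then $\OPT$ joins $x_i$ to the three distinct nodes $x_1$, $x_{i-1}$ and $x_k$, which is impossible. If $j<i$, consider the path
\[
x_{j-1}x_{j-2}\ldots x_1\;\;x_ix_{i-1}\ldots x_j\;\;x_kx_{k-1}\ldots x_{i+1}.
\]
It has node set $S$, and it is obtained from $R$ by trading $x_{j-1}x_j$ and $x_ix_{i+1}$ for the two chords. This violates \eqref{eq:max}.
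\end{proof}

For a rerouting $R=x_1\ldots x_k$, let $\ell(R)$ be the largest $i$ such that $x_1x_i$ is a left chord, with $\ell(R):=1$ if there is no left chord. Let $r(R)$ be the same quantity for the reversed path. We now fix a rerouting $R=x_1\ldots x_k$ that maximizes $\ell(R)+r(R)$. Let $A$ be the set of its first $\ell(R)$ nodes, and $B$ the set of its last $r(R)$ nodes.

The sets $A$ and $B$ are disjoint. This follows from Claim \ref{clm:cross} if $R$ has chords of both kinds, from Claim \ref{clm:rotate}.2 if it has chords of one kind only, and from $k\geq 2$ if it has none.

\begin{claim}\label{clm:pay}
Each of $A$ and $B$ has at least $g$ nodes or contains a node $v$ with $d_{\OPT}(v)\leq 1$.
\end{claim}
\begin{proof}
By symmetry it suffices to treat $A$. Put $\ell:=\ell(R)$, and suppose that $\ell<g$ and that every node of $A$ has degree $2$ in $\OPT$. By Claim \ref{clm:leave}, both $\OPT$-neighbors of $x_1$ are in $S$. One of them differs from $x_2$, so $\ell\geq 3$, and both of them are in $A$ by the definition of $\ell$. By Claim \ref{clm:rotate}, the cycle $C:=x_1\ldots x_\ell x_1$ is forbidden and $x_{\ell-1}x_\ell\in\OPT$. Since no forbidden cycle has length in $\{5,\ldots,g-1\}$, we have $\ell\in\{3,4\}$. We show that $C\subseteq\OPT$, which contradicts the feasibility of $\OPT$.

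\medskip\noindent\textbf{(1) $\ell=3$.} We know that $x_1x_3,x_2x_3\in\OPT$. The other $\OPT$-neighbor of $x_1$ can only be $x_2$, so $C\subseteq\OPT$.

\medskip\noindent\textbf{(2) $\ell=4$.} We know that $x_1x_4,x_3x_4\in\OPT$. If $x_1x_3$ were in $\OPT$, then Claim \ref{clm:rotate}.2 applied to this chord would give $x_3x_4\notin\OPT$. Thus $x_1x_3\notin\OPT$, and the other $\OPT$-neighbor of $x_1$ is $x_2$.

Consider the rerouting $R':=x_3x_2x_1x_4x_5\ldots x_k$. By Claim \ref{clm:cross}, each right chord $x_jx_k$ of $R$ has $j>4$, and these nodes have the same positions in $R$ and $R'$. Hence $r(R')\geq r(R)$, and the choice of $R$ gives $\ell(R')\leq 4$. Together with Claim \ref{clm:leave}, this shows that both $\OPT$-neighbors of $x_3$ lie in $\{x_1,x_2,x_4\}$. As $x_1x_3\notin\OPT$, we get $x_2x_3\in\OPT$. Again $C\subseteq\OPT$.
\end{proof}

We can now conclude. The degrees of the nodes of $P$ in $M$ add up to $2k-2$, so
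\[
\gap(P)=2-\sum_{v\in S}\big(2-\alpha\,d_{\OPT}(v)\big).
\]
Every term of the sum is at least $2-2\alpha=1/g$, and a term with $d_{\OPT}(v)\leq1$ is larger than $1$. By Claim \ref{clm:pay}, each of the disjoint sets $A$ and $B$ contributes at least $1$ to the sum. Therefore $\gap(P)\leq 0$, and $P$ is not poor. \qed

\section{Proof of Lemma \ref{lem:pullback}}
\label{sec:pullback}

\noindent\textbf{(1)} No two sets $D_i$ are close, so they are pairwise node-disjoint. The effects of the $D_i$ on the size and on the number of edges of $\OPT$ therefore add up, which gives the two numerical statements. Moreover, each node has the same incident edges in $M'$ as in $M$ or in one of the $M\triangle D_i$. So $M'$ is a 2-matching.

Suppose that $M'$ contains a forbidden cycle $C$. Then $C\setminus M$ is nonempty, and each of its edges belongs to some $D_i$. If they all belong to the same $D_i$, then $C\subseteq M\triangle D_i$, although $M\triangle D_i$ is feasible. Otherwise, two edges of $C\setminus M$ that are consecutive along $C$ belong to different sets $D_i$ and $D_j$. The part of $C$ between them is a path of $M$ with fewer than $L$ edges, so $D_i$ and $D_j$ are close. Both cases are impossible, and $M'$ is feasible.

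\medskip\noindent\textbf{(2)} Let $I$ be the set of indices $i$ such that $D_i$ is close to $F$ in $M$. The nodes within distance $L$ of a node $v$ in $M$ are covered by two paths of $M$ that start at $v$ and have at most $L$ edges each. Such a path meets at most one of the sets $V(D_i)$. Hence $|I|\leq 2|V(F)|\leq 4|F|$. Define
\[
N:=M\triangle\bigcup_{i\in I}D_i .
\]
By part (1), applied to the sets $D_i$ with $i\in I$, the 2-matching $N$ is feasible and $|N|=|M|$. We show that $F$ is augmenting for $N$. This is enough, because $N\triangle F$ differs from $M$ in at most $4g|I|+|F|\leq(16g+1)|F|$ edges.

The sets $N$ and $M'$ differ only in the $D_j$ with $j\notin I$, and these do not touch $V(F)$. So $N$ and $M'$ agree on all edges incident to $V(F)$, and in particular
\[
|N\triangle F|-|N|=|M'\triangle F|-|M'|>0 .
\]
A node of $V(F)$ has the same degree in $N\triangle F$ as in $M'\triangle F$. Any other node has the same degree in $N\triangle F$ as in $N$. Thus $N\triangle F$ is a 2-matching.

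Finally, suppose that $N\triangle F$ contains a forbidden cycle $C$. Since $N$ is feasible, $C$ has an edge in $F$. Since $M'\triangle F$ is feasible, $C$ also has an edge in some $D_j$ with $j\notin I$. Start at an endpoint of the latter edge, and follow $C$ until it first reaches a node of
\[
W:=V(F)\cup\bigcup_{i\in I}V(D_i).
\]
Each edge traversed has an endpoint outside $W$, so it lies neither in $F$ nor in any $D_i$ with $i\in I$. Being in $N\triangle F$, it must be in $M$. We have found a path of $M$ with at most $L$ edges from $V(D_j)$ to $W$. So $D_j$ is close to $F$, or it is close to some $D_i$ with $i\in I$. The first possibility contradicts $j\notin I$, and the second contradicts the hypothesis of the lemma. \qed

\appendix

\section{Proof of Theorem \ref{thr:tight}}

In this appendix $K$ is an arbitrary positive integer. There are cubic graphs of girth larger than $K$ \cite{ES63}, and taking the bipartite double cover does not decrease the girth. Let $Q$ be a cubic bipartite graph of girth larger than $K$. Being regular and bipartite, $Q$ has a perfect matching $J$.

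We obtain $G$ by replacing each node $u$ of $Q$ with a cycle $C_u=c_1c_2\ldots c_gc_1$. The edge of $J$ at $u$ is attached to $c_g$, and the other two edges of $Q$ at $u$ are attached to $c_2$ and $c_3$, one to each. The edges inherited from $Q$ are called \emph{outer}. Since $g\geq 5$, the node $c_g$ is adjacent to neither $c_2$ nor $c_3$.

For the first 2-matching, take the outer edges not in $J$, together with $C_u\setminus\{c_2c_3\}$ for every $u$. All degrees are $2$, so it has $n$ edges. Each of its cycles follows a cycle of $Q$, and is therefore longer than $K$.

For the second, let $M$ consist of $J$ together with $C_u\setminus\{c_gc_1\}$ for every $u$. Its components are paths with $2g$ nodes, so $|M|=(1-\frac1{2g})n$. Let $|F|\leq K$, and suppose that $M':=M\triangle F$ is a 2-matching that contains no cycle $C_u$. We show that $|M'|\leq|M|$. Let $f(u)$ be the number of outer edges of $F$ at $C_u$, and put
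\[
\delta(u):=\sum_{v\in V(C_u)}d_{M'}(v)-(2g-1),\qquad\text{so that}\qquad\sum_u\delta(u)=2(|M'|-|M|).
\]
Clearly $\delta(u)\leq 1$. The sum of the degrees on $C_u$ has the same parity as the number of outer edges of $M'$ at $C_u$, which has the parity of $1+f(u)$. Hence $\delta(u)\equiv f(u)\pmod 2$.

Suppose that $\delta(u)=1$, so that all nodes of $C_u$ have degree $2$ in $M'$. The number of outer edges of $M'$ at $C_u$ is even, and it is not zero because $C_u\not\subseteq M'$. So there are two of them, and $M'$ misses exactly one edge of $C_u$. The missing edge joins the two nodes where these outer edges are attached, which must then be $c_2$ and $c_3$. It follows that $f(u)=3$.

In summary, $\delta(u)\leq 1$ if $f(u)=3$, $\delta(u)\leq-1$ if $f(u)=1$, and $\delta(u)\leq 0$ otherwise. The outer edges of $F$ form a forest in $Q$, since the girth of $Q$ exceeds $K$. A forest has at least as many leaves as nodes of degree $3$. Therefore $\sum_u\delta(u)\leq 0$. \qed

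\begin{remark}
Take $g=5$ and regard $G$ as an instance of $(1,2)$-TSP. Our algorithm can reach $M$ by adding one edge at a time, and it then stops. The endpoints of the paths of $M$ are pairwise non-adjacent, so every tour containing $M$ has length $11n/10$. On the other hand, the first 2-matching gives a tour of length at most $n+n/K$. Hence no constant bound on the size of the augmenting sets brings the ratio of this algorithm below $11/10$.
\end{remark}

\end{document}
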